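\documentclass{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cla}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qu}[thm]{Question}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}

\title{Coloring a Matroid and a Gammoid with Two Extra Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if an arbitrary matroid and a gammoid, for example a partition matroid, are both $k$-colorable, then their intersection is $(k+2)$-colorable. This is within one color of the bound conjectured by Aharoni and Berger, and $k+1$ colors can be necessary for every $k\ge2$. It follows that the $n$ bases in Rota's basis conjecture can always be covered by $n+2$ transversal bases, improving the bound $(1+o(1))n$ of Montgomery and Sauermann. We also extend Galvin's list coloring theorem to any two gammoids.
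\end{abstract}

\section{Introduction}

The \textit{chromatic number} $\chi(M)$ of a loopless matroid $M$ is the smallest number of independent sets that partition its ground set, and $M$ is \textit{$k$-colorable} if $\chi(M)\le k$. Edmonds~\cite{edmonds} showed that this holds exactly when $|S|\le k\,r(S)$ for every set $S$, where $r$ is the rank function.

For two matroids $M_1,M_2$ on a set $E$, the \textit{common chromatic number} $\chi(M_1,M_2)$ is the smallest number of common independent sets that partition $E$. The \textit{common list chromatic number} $\chi_\ell(M_1,M_2)$ is the smallest $k$ such that, whenever each element has a list of $k$ colors, the elements can be colored from their lists with all color classes independent in both matroids. Clearly
\[
\max\{\chi(M_1),\chi(M_2)\}\le\chi(M_1,M_2)\le\chi_\ell(M_1,M_2).
\]
For two partition matroids the three numbers coincide, by the theorems of K\H{o}nig and Galvin~\cite{galvin}. Garami~\cite{garami} recently showed that the second inequality can be strict for a graphic matroid and a partition matroid, and asked whether its gap is bounded by a constant.

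The corresponding problem for the first inequality is older. A conjecture of Aharoni and Berger~\cite{ab}, stated in a slightly sharper form in~\cite[Conjecture~1.4]{abz}, asserts that
\[
\chi(M_1,M_2)\le\max\{\chi(M_1),\chi(M_2)\}+1.
\]
A known example shows that the extra color is needed for every value $k\ge2$ of the maximum; see~\cite{hkk} for the graph involved. Fix a triangle of $K_4$, and replace each of the other three edges by $k-1$ parallel copies. Put each edge of the triangle in one class with the copies of its opposite edge. The graphic matroid and the resulting partition matroid both have chromatic number $k$. Their common bases are stars, and a star contains an even number of edges of the triangle, so the $3k$ edges cannot be split into $k$ common bases.

The case in which $M_2$ is a partition matroid is of particular interest, since it is the setting of Rota's basis conjecture~\cite{hr}. Let $B_1,\dots,B_n$ be disjoint bases of a matroid of rank $n$. A \textit{transversal basis} is a basis with one element from each $B_i$. Rota conjectured that $B_1\cup\dots\cup B_n$ can be covered by $n$ transversal bases.

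\subsection{Previous work}

Write $k=\max\{\chi(M_1),\chi(M_2)\}$. Aharoni and Berger~\cite{ab} proved $\chi(M_1,M_2)\le2k$, and Berger and Guo~\cite{bg} improved this to $\chi(M_1)+\chi(M_2)$. The conjectured bound holds for $k=2$~\cite{abz}. When $M_2$ is a partition matroid, Arndt, Moseley, Pruhs, and Zlatin~\cite{ampz} obtained $\chi(M_1)+\chi(M_2)-1$. The same authors and Swamy~\cite{ampsz} proved the general bound $k+O(k^{4/5}\log^{1/5}|E|)$ for $k$ large compared with $\log|E|$. Deciding whether $k$ colors suffice is NP-hard already for a graphic matroid and a partition matroid~\cite{hkk}.

In Rota's setting, the bound of Aharoni and Berger gives a cover by $2n$ transversal bases. Pokrovskiy~\cite{pokrovskiy} showed that $n$ transversal bases can cover all but $o(n^2)$ elements, and Montgomery and Sauermann~\cite{ms} showed that $(1+o(1))n$ can cover all of them.

Davies and McDiarmid~\cite{dm} proved that $k$ colors suffice if \emph{both} matroids are strongly base-orderable. This class contains the gammoids, which in turn include all partition, laminar, and transversal matroids. Kir\'aly and Pap~\cite{kp} proved $\chi_\ell=\chi$ for two transversal matroids. Garami~\cite{garami} proved it for strongly base-orderable matroids when $k=2$, and asked whether it holds for all $k$.

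\subsection{Our results}

Our main result comes within one color of the Aharoni--Berger conjecture when one matroid is a gammoid. Nothing is assumed about the other.

\begin{thm}\label{thm:main}
Let $M_1$ be a loopless matroid and $M_2$ a loopless gammoid on the same ground set. Then
\[
\chi(M_1,M_2)\le\max\{\chi(M_1),\chi(M_2)\}+2.
\]
\end{thm}

By the example above, the optimal additive constant for such pairs is either $1$ or $2$. For Rota's conjecture we obtain the following, in every matroid and every rank.

\begin{cor}\label{cor:rota}
Any $n$ disjoint bases of a matroid of rank $n$ can be covered by $n+2$ transversal bases. These can be chosen so that $n$ of them cover all but at most $n-1$ elements.
\end{cor}

We construct the color classes one at a time. The example shows that a step may have to set some elements aside. We prove that each such element can be paid for by splitting the remaining matroid into one more direct summand. Summands never merge again, so the losses do not accumulate over the $k$ steps. An exchange argument then keeps the elements set aside within two color classes.

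Several ingredients have precedents. Removing color classes while controlling the density of the remainder is the strategy of~\cite{ampsz}. Splitting along tight sets and counting fractional coordinates are standard in iterative rounding~\cite{losz}. Matroid densities serve as prices in a fixed-point argument in~\cite{kalantarzadeh}. Our exact count, in which a global upper bound meets a sum of local lower bounds, is in the spirit of fair splitting theorems such as~\cite{am}.

The reduction that we use for gammoids also answers Garami's question on strongly base-orderable matroids for this subclass.

\begin{thm}\label{thm:list}
If $M_1$ and $M_2$ are loopless gammoids on the same ground set, then $\chi_\ell(M_1,M_2)=\chi(M_1,M_2)$.
\end{thm}

\subsection{Preliminaries}\label{sec:prelim}

Ground sets are finite and nonempty. We write $S+e$ for $S\cup\{e\}$, and $x(S)$ for $\sum_{e\in S}x_e$. A \textit{gammoid} is given by a digraph and two vertex sets $E$ and $Z$; a subset of $E$ is independent if its elements are the initial vertices of vertex-disjoint directed paths ending in $Z$. We call the classes of a given partition \textit{rows}. A set is \textit{rainbow} if it meets every row at most once, and is a \textit{transversal} if it meets every row exactly once.

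A \textit{flag} of a loopless matroid $M$ on $V$ is a chain of flats $\emptyset=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_b=V$. Its \textit{layers} are the sets $L_i=F_i\setminus F_{i-1}$. The \textit{minor} of $L_i$ is the loopless matroid $(M|F_i)/F_{i-1}$, and we denote its rank function by $r_i$. \textit{Splitting} $M$ along the flag means replacing it by the direct sum of these minors. This preserves the rank, and every independent set of the new matroid is independent in $M$.

The following lemma describes the classical principal partition; see~\cite{fujishige}.

\begin{lem}\label{lem:density}
Let $M$ be a loopless matroid on $V$, and let $a\in\bR^V_{\ge0}$. There is a unique flag, with numbers $\lambda_1>\dots>\lambda_b\ge0$, such that for every $i$,
\begin{equation}\label{eq:density}
a(S)\le\lambda_i\,r_i(S)\quad\text{for all }S\subseteq L_i,\qquad a(L_i)=\lambda_i\,r_i(L_i).
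\end{equation}
The \emph{density vector} $\rho$, given by $\rho_e=\lambda_i$ for $e\in L_i$, is a continuous function of $a$.
\end{lem}

\begin{proof}
Let $F_1$ be the union of the nonempty sets maximizing $a(S)/r(S)$. By submodularity it is itself a maximizer, and hence a flat. Contracting $F_1$ and repeating gives existence.

Now consider any flag satisfying~\eqref{eq:density} with $\lambda_1\ge\dots\ge\lambda_b\ge0$. Every $S\subseteq V$ satisfies $a(S)\le\sum_i\lambda_ir_i(S\cap L_i)\le\lambda_1r(S)$. The largest set with $a(S)=\lambda_1r(S)$ is the union of the layers with $\lambda_i=\lambda_1$. Thus this union and $\lambda_1$ are determined by $a$, and by induction so is $\rho$. This gives uniqueness. There are finitely many flags, and for each of them these weak conditions are closed in $(a,\lambda)$. Hence $a\mapsto\rho$ has a closed graph. Since $0\le\rho_e\le a(V)$, it is continuous.
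\end{proof}

We use two more standard facts. If $f$ is submodular and $f(\emptyset)=0$, then $u\mapsto\int_0^\infty f(\{e\colon u_e\ge\theta\})\,d\theta$ is convex on the nonnegative orthant~\cite{lovasz}. Kakutani's theorem~\cite{kakutani} states that a set-valued map from a nonempty compact convex subset of $\bR^d$ to itself has a fixed point if its graph is closed and its values are nonempty and convex.

\section{Coloring of two matroids}

\subsection{Removing one transversal}

The following proposition is the main step. It removes a transversal $J$ and leaves exactly $k-1$ bases. To make $J$ independent we must discard a set $D$, but each element of $D$ comes with a layer of its own.

\begin{prop}\label{prop:step}
Let $k\ge2$. Let $E$ be partitioned into $n$ rows of size $k$, and let $\mathcal Q$ be a second partition of $E$ into nonempty sets. For each $Q\in\mathcal Q$, let $M_Q$ be a loopless matroid on $Q+t_Q$, where $t_Q\notin E$. Suppose that $Q$ is the union of $k$ disjoint bases of $M_Q$, and that
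\begin{equation}\label{eq:strict}
|S|<k\,r(S)\qquad\text{whenever }\emptyset\ne S\subsetneq Q.
\end{equation}
Then there are a transversal $J$, a set $D\subseteq J$, and a flag of each $M_Q$ such that, for every $Q\in\mathcal Q$,
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $(J\setminus D)\cap Q$ is independent in $M_Q$;
\item every layer contains exactly one element of $(D\cap Q)+t_Q$;
\item for every layer $L$, the set $(L\cap Q)\setminus J$ is the union of $k-1$ disjoint bases of the minor of $L$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $r_Q$ be the rank of $M_Q$, so that $\sum_Qr_Q=n$. Put $\eps=1/(2n)$ and $U=k(|E|+1)^2$, and fix a positive integer $N$ with $|E|(3/4)^N<1$. Choose $\eta\in\bR^E$ with $\|\eta\|_1<\eps^2/2$ whose coordinates are linearly independent in the $\bQ$-vector space $\bR/\bQ$.

Let $Y$ be the polytope of vectors $y\in\bR^E_{\ge0}$ that sum to $1$ on every row. Let $g\colon[0,1]\to[0,1]$ equal $1$ on $[0,2/3]$, equal $0$ on $[3/4,1]$, and be linear in between. For $y\in Y$ and $Q\in\mathcal Q$, give each $e\in Q$ the weight $g(y_e)$, give $t_Q$ the weight $\eps$, and apply Lemma~\ref{lem:density} to $M_Q$. We call the result the \textit{flag of $Q$ at $y$}. In terms of this flag, define
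\[
w_e(y)=\rho_e-\rho_{t_Q}\quad(e\in Q),\qquad \omega_Q(y)=\lambda_1-\lambda_b,\qquad m_Q(y)=\min\{b-1,b'\},
\]
where $b'$ is the number of layers containing an element $e\in Q$ with $2/3<y_e<3/4$. The functions $w_e$ and $\omega_Q$ are continuous, and $|w_e|\le|E|+1$. The vector $w(y)$ takes at most $b-1$ nonzero values on $Q$, and all layers not counted by $b'$ have rational density. Therefore
\begin{equation}\label{eq:dim}
\text{the numbers $w_e(y)$, $e\in Q$, span a subspace of $\bR/\bQ$ of dimension at most $m_Q(y)$.}
\end{equation}

Distinct densities stay distinct under a small change of $y$, so $m_Q$ is lower semicontinuous. Let $\overline m_Q(y)$ be the largest value that $m_Q$ takes in every neighborhood of $y$ in $Y$. Then $\overline m_Q$ is upper semicontinuous, and $0\le m_Q\le\overline m_Q\le r_Q-1$.

\begin{cla}\label{cla:fixed}
There are $y\in Y$, $u\in[0,U]^E$, and real numbers $s_Q\in[0,r_Q-1]$ such that the following hold, where $z_e=y_e^N$ and $f_Q(S)=\min\{r(S),r_Q-s_Q\}$.
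\begin{enumerate}[label=\textup{(F\arabic*)},nosep,leftmargin=3em]
\item If $y_e>0$, then $e$ maximizes $w_e(y)-u_e+\eta_e$ within its row.
\item For every $Q$ and $\theta\in(0,U]$, the set $A_{Q,\theta}=\{e\in Q\colon u_e\ge\theta\}$ maximizes $z(S)-f_Q(S)$ over $S\subseteq Q$.
\item $m_Q(y)\le s_Q\le\overline m_Q(y)$ for every $Q$.
\end{enumerate}
\end{cla}

\begin{proof}
Map $(y,u,s)$ to the set of triples $(y',u',s')$ such that $y'$ maximizes $(w(y)-u+\eta)\cdot y'$ over $Y$, the vector $u'$ maximizes
\[
\sum_Q\int_0^U(z-f_Q)\bigl(\{e\in Q\colon u'_e\ge\theta\}\bigr)\,d\theta
\]
over $[0,U]^E$, and $s'_Q\in[m_Q(y),\overline m_Q(y)]$ for all $Q$. Each $f_Q$ is submodular, so the displayed function is concave in $u'$. Hence the values of the map are nonempty and convex. Its graph is closed, by the joint continuity of the two objective functions and the semicontinuity of $m_Q$ and $\overline m_Q$. Kakutani's theorem gives a fixed point, which satisfies (F1) and (F3).

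All the integrands can be maximized simultaneously by a vector in $\{0,U\}^E$. Thus (F2) holds for almost all $\theta$. It then holds for all $\theta\in(0,U]$, since each set $A_{Q,\theta}$ occurs for an interval of values of positive length.
\end{proof}

Informally, $w$ rewards the removal of elements from dense parts, $u$ enforces independence, and $s_Q$ is the number of places left empty in a basis of $M_Q$. Fix $y,u,s$ as in the claim, and put
\[
H=\{e\colon y_e>3/4\},\qquad D=\{e\colon 2/3\le y_e\le3/4\},\qquad J=H\cup D,\qquad X=\{e\colon0<y_e<1\}.
\]
Let $d_Q=|D\cap Q|$. The choice of $N$ gives $z(E\setminus H)<1$, and hence
\begin{equation}\label{eq:heavy}
|H\cap S|>z(S)-1\qquad\text{for every }S\subseteq E.
\end{equation}
A \textit{level} is a nonempty set of the form $\Lambda=\{e\in Q\colon u_e=\theta\}$. It is \textit{inner} if $0<\theta<U$.

\begin{cla}\label{cla:count}
The set $J$ is a transversal, and $\lceil s_Q\rceil=\overline m_Q(y)=d_Q$ for every $Q$. Every level $\Lambda$ contains at most one element of $H\cap X$; if it contains one, then it is inner and $z(\Lambda)$ is an integer.
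\end{cla}

\begin{proof}
Suppose that $X$ meets $p$ rows and $q$ inner levels. Each of these rows contains at least two elements of $X$. By (F1), for $e\in X$ the number $\eta_e$ equals $u_e-w_e(y)$ plus a number depending only on the row of $e$. Since $0$ and $U$ are rational, the choice of $\eta$ and~\eqref{eq:dim} give
\begin{equation}\label{eq:generic}
2p\le|X|\le p+q+\sum_Qm_Q(y).
\end{equation}

Let $\Lambda=\{e\in Q\colon u_e=\theta\}$ be an inner level, and put $A=A_{Q,\theta}$. Both $A$ and $A\setminus\Lambda$ are maximizers in (F2), so $z(\Lambda)=f_Q(A)-f_Q(A\setminus\Lambda)$. This is an integer unless $s_Q$ is not an integer and $f_Q(A\setminus\Lambda)<f_Q(A)=r_Q-s_Q$. For each $Q$, this exception occurs for at most one level. Let $q'$ be the number of inner levels that meet $X$ and have integral $z(\Lambda)$. By (F3), we get $q+\sum_Qm_Q(y)\le q'+\sum_Q\lceil s_Q\rceil$.

For a level counted by $q'$, the number $z(\Lambda\cap X)$ is a positive integer, so $\Lambda$ meets $H\cap X$ by~\eqref{eq:heavy}. Hence $q'\le|H\cap X|$. For $y'$ near $y$, only elements of $D$ can satisfy $2/3<y'_e<3/4$, so $\lceil s_Q\rceil\le\overline m_Q(y)\le d_Q$. Finally, no row contains two elements of $J$. Together with~\eqref{eq:generic}, these facts give
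\[
|H\cap X|+|D|\le p\le q'+\sum_Q\lceil s_Q\rceil\le|H\cap X|+|D|.
\]
Equality holds throughout. The first equality shows that every row meeting $X$ meets $J$, and every other row contains an element with $y_e=1$. The last gives $\lceil s_Q\rceil=d_Q$ for all $Q$ and $q'=|H\cap X|$, which proves the remaining assertions.
\end{proof}

Define $\delta\in\bR^E$ by $\delta_e=1-1/k$ for $e\in J$ and $\delta_e=-1/k$ otherwise, so that $\delta(S)=|J\cap S|-|S|/k$. The maximum over a row is at least the average, so (F1) gives
\begin{equation}\label{eq:gain}
\sum_Q\int_0^U\delta(A_{Q,\theta})\,d\theta=u\cdot\delta\le w(y)\cdot\delta+\|\eta\|_1.
\end{equation}

\begin{cla}\label{cla:independent}
We have $w(y)\cdot\delta\ge-\|\eta\|_1$. For every $Q$, the set $H\cap Q$ is independent and $|J\cap Q|=r_Q$.
\end{cla}

\begin{proof}
Let $\nu_Q\ge0$ be the maximum value in (F2). We first show that every $A=A_{Q,\theta}$ satisfies $|J\cap A|\ge r(A)$. We know that $z(A)\ge f_Q(A)$, so this follows from~\eqref{eq:heavy} if $f_Q(A)=r(A)$. Otherwise $f_Q(A)=f_Q(Q)=r_Q-s_Q$. Then (F2) forces $z(Q\setminus A)=0$, so $D\cap Q\subseteq A$, while~\eqref{eq:heavy} gives $|H\cap A|\ge r_Q-d_Q$. Thus $|J\cap A|\ge r_Q$ in this case. In both cases,
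\[
\delta(A)\ge r(A)-|A|/k\ge0.
\]
With~\eqref{eq:gain}, this proves the first assertion.

The right side of~\eqref{eq:gain} is at most $|E|(|E|+1)+1<U/k$, and each $\delta(A)$ is a multiple of $1/k$. Hence for every $Q$ some $A=A_{Q,\theta}$ has $\delta(A)=0$. Then $|A|=k\,r(A)$, so $A=Q$ or $A=\emptyset$ by~\eqref{eq:strict}.

If $A=Q$, then $|J\cap Q|=r_Q$ and $\nu_Q=z(Q)-r_Q+s_Q<|H\cap Q|+1-r_Q+d_Q=1$. Suppose that $A=\emptyset$, so that $\nu_Q=0$. Every level satisfies $|H\cap\Lambda|\le z(\Lambda)$. This is clear if $\Lambda$ misses $H\cap X$; otherwise $z(\Lambda)$ is an integer exceeding $|H\cap\Lambda|-1$, by Claim~\ref{cla:count}. Therefore $|H\cap Q|\le z(Q)\le r_Q-s_Q$, and so $|H\cap Q|\le r_Q-d_Q$. In both cases $\nu_Q<1$ and $|J\cap Q|\le r_Q$. Since $|J|=n=\sum_Qr_Q$, we have $|J\cap Q|=r_Q$ for every $Q$.

Suppose that $H\cap Q$ contains a circuit $C$, and let $\theta$ be the minimum of $u$ on $C$. If $\theta=U$, then $C$ misses $X$ by Claim~\ref{cla:count}. This gives $z(C)-f_Q(C)\ge|C|-r(C)=1>\nu_Q$, a contradiction. If $\theta<U$, then $A'=\{e\in Q\colon u_e>\theta\}$ is a maximizer in (F2). The nonempty set $S=C\setminus A'$ lies in one level, so it contains at most one element of $X$. Hence
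\[
z(S)>|S|-1\ge r(A'\cup S)-r(A')\ge f_Q(A'\cup S)-f_Q(A').
\]
Thus $A'\cup S$ has a larger value than $A'$ in (F2), again a contradiction.
\end{proof}

This proves (i). It remains to find the flags. Fix $Q$, and call $y'\in Y$ \textit{suitable} if $m_Q(y')=d_Q$, if $y'_e>3/4$ on $H$, and if $y'_e<2/3$ on $E\setminus J$. Since $\overline m_Q(y)=d_Q$, every neighborhood of $y$ contains a suitable point.

Consider the flag of $Q$ at a suitable point $y'$. The weights are $1$ on $Q\setminus J$ and $0$ on $H\cap Q$. The equality $m_Q(y')=d_Q$ shows that $b\ge d_Q+1$, and that the elements of $D\cap Q$ lie in distinct layers and have weights in $(0,1)$. Let $\phi_i$ be the total weight of the elements of $(D\cap Q)+t_Q$ in $L_i$, so that $0\le\phi_i<1+\eps$. Put $\kappa_i=r_i(L_i)$ and $\sigma_i=|(L_i\cap Q)\setminus J|-(k-1)\kappa_i$. The $\sigma_i$ are integers. By~\eqref{eq:density} and Claim~\ref{cla:independent},
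\begin{equation}\label{eq:layer}
\sigma_i+\phi_i=(\lambda_i-k+1)\kappa_i\qquad\text{and}\qquad\sum_{i=1}^b\sigma_i=0.
\end{equation}

\begin{cla}\label{cla:flat}
We have $\omega_Q(y)<\eps^2$ for every $Q$.
\end{cla}

\begin{proof}
Let $y'$ be suitable for $Q$. If $\lambda_i\ge k-1+\eps$, then $\sigma_i\ge\eps-\phi_i>-1$, so $\sigma_i\ge0$. Otherwise $\sigma_i<\eps\kappa_i<1$, so $\sigma_i\le0$. The $\lambda_i$ decrease and the $\sigma_i$ sum to zero, so all partial sums $\sigma_1+\dots+\sigma_i$ are nonnegative. In other words, $|(F_i\cap Q)\setminus J|\ge(k-1)r(F_i)$.

For $0<i<b$ we have $0<r(F_i)<r_Q$, so~\eqref{eq:strict} gives $|F_i\cap Q|\le k\,r(F_i)-1$. Consequently
\[
\delta(F_i\cap Q)=\frac{k-1}{k}|F_i\cap Q|-|(F_i\cap Q)\setminus J|\le-\frac{k-1}{k}\le-\frac12.
\]
Since $\delta(Q)=0$, summation by parts yields
\[
\sum_{e\in Q}w_e(y')\delta_e=\sum_{i=1}^{b-1}(\lambda_i-\lambda_{i+1})\,\delta(F_i\cap Q)\le-\frac12\,\omega_Q(y').
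\]
By continuity, the inequality between the two ends also holds at $y$. Summing over $Q$ and using Claim~\ref{cla:independent}, we get $\sum_Q\omega_Q(y)\le2\|\eta\|_1<\eps^2$.
\end{proof}

For each $Q$, take its flag at a suitable point $y'$ with $\omega_Q(y')<\eps^2$. Put $\Phi=\sum_i\phi_i\ge\eps$. Summing~\eqref{eq:layer} shows that $\lambda_1-k+1\ge\Phi/r_Q\ge2\eps\Phi$. Hence $\lambda_i-k+1>2\eps\Phi-\eps^2\ge\eps\Phi$ for every $i$, and
\[
\sigma_i>\eps\Phi-\phi_i\ge-(1-\eps)\phi_i>-1.
\]
The $\sigma_i$ are integers with sum zero, so they all vanish. Now~\eqref{eq:layer} gives $\phi_i>0$, so every layer meets $(D\cap Q)+t_Q$. This set has $d_Q+1\le b$ elements, and (ii) follows.

In particular, $\phi_i<1$. For every $S\subseteq(L_i\cap Q)\setminus J$, we therefore have
\[
|S|\le\lambda_i\,r_i(S)=(k-1)r_i(S)+\phi_i\,\frac{r_i(S)}{\kappa_i}<(k-1)r_i(S)+1.
\]
By Edmonds' theorem, $(L_i\cap Q)\setminus J$ can be partitioned into $k-1$ independent sets of the minor of $L_i$. They are bases because $\sigma_i=0$. This proves (iii).
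\end{proof}

\subsection{Two reserve colors}

We now iterate Proposition~\ref{prop:step}. In the next statement, $T$ holds the elements that have been set aside.

\begin{prop}\label{prop:induction}
Let $k\ge1$, and let $M$ be a loopless matroid of rank $n$ on a disjoint union $E\cup T$, where $E$ is the union of $k$ disjoint bases. Suppose that $M$ is the direct sum of $\beta$ matroids, whose ground sets we call blocks. Let $E\cup T$ be partitioned into $n$ rows, each containing $k$ elements of $E$.

If every block and every row contains at most two elements of $T$, then $E\cup T$ can be partitioned into $k+2$ rainbow independent sets, possibly empty, two of which together have at most $|T|+n-\beta$ elements.
\end{prop}

\begin{proof}
We use induction on $k$. Suppose that for some block $B$ there is a set $S$ with $\emptyset\ne S\subsetneq B\cap E$ and $|S|=k\,r(S)$. Then each of the $k$ bases contains a basis of $S$. Splitting the block along $\emptyset\subsetneq\operatorname{cl}(S)\subsetneq B$ therefore preserves the hypotheses and increases $\beta$. So we may assume that~\eqref{eq:strict} holds for all the sets $Q=B\cap E$.

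Regard $T$ as the edge set of a bipartite multigraph between blocks and rows. Its maximum degree is at most two, so $T$ splits into two matchings $T_0$ and $T_1$. Each of them meets every block and every row at most once, and hence is rainbow and independent. If $k=1$, the sets $E,T_0,T_1$ form the required partition.

Let $k\ge2$. For each block $B$, with $Q=B\cap E$, let $t_Q$ be the element of $T_0\cap B$. If there is none, let $t_Q$ be a temporary parallel copy of an element of $Q$. Apply Proposition~\ref{prop:step} to the restrictions to the sets $Q+t_Q$, obtaining $J$, $D$, and the flags. Extend each flag to its whole block by taking closures, split along it, and delete the temporary elements. Call the resulting matroid $M'$. It is loopless and has $\beta+|D|$ blocks, each containing at most one element of $T_0\cup D$. Moreover, $E\setminus J$ is the union of $k-1$ disjoint bases of $M'$.

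Adding $D$ to $T$ might put three elements of $T$ in one row. We prevent this by exchanges with $T_1$. The set $J\setminus D$ is independent in $M$. For each $t\in T_1$ such that $(J\setminus D)+t$ is dependent in $M$, choose an element $\pi(t)\ne t$ of its unique circuit. Note that $\pi(t)$ and $t$ lie in the same block of $M$. Let $R$ be the smallest subset of $J$ that contains $D$ and contains $\pi(t)$ whenever $\pi(t)$ is defined and the row of $t$ meets $R$. Let $W$ be the set of elements of $T_1$ whose rows meet $R$. Then $R=D\cup\pi(W)$, where undefined values are ignored. Put
\[
I=(J\setminus R)\cup W\qquad\text{and}\qquad T'=(T\setminus W)\cup R.
\]

The set $I$ is rainbow, since each element of $W$ replaces the element of $J$ in its row. It is independent in $M$: in each block at most one element $t$ is added to $J\setminus D$, and if this creates a circuit, then $\pi(t)$ is removed.

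A row meeting $R$ contains no element of $T_1\setminus W$, so every row contains at most two elements of $T'$. Each block of $M$ contains at most one element of $(T_1\setminus W)\cup\pi(W)$, and the other elements of $T'$ lie in $T_0\cup D$. Hence every block of $M'$ also contains at most two elements of $T'$.

Apply the induction hypothesis to the restriction of $M'$ to $(E\setminus J)\cup T'$. It gives $k+1$ rainbow sets that are independent in $M'$, and hence in $M$. Two of them together have at most $|T'|+n-\beta-|D|\le|T|+n-\beta$ elements. Adding $I$ completes the partition.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rota}]
Restrict the matroid to the union of the given bases, and take these bases as the rows. Apply Proposition~\ref{prop:induction} with $k=n$, $T=\emptyset$, and $\beta=1$. Since every row is a basis, each of the resulting rainbow independent sets extends to a transversal basis, one row at a time.
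\end{proof}

\subsection{Gammoids}

We encode a gammoid by two partitions. The construction is a colored version of the vertex splitting that relates gammoids to transversal matroids~\cite{ip}. We write $[K]=\{1,\dots,K\}$.

\begin{lem}\label{lem:gammoid}
Let $c\colon E\to[k]$ be a coloring whose classes are independent in a gammoid, and let $K\ge k$. There are a set $E^+\supseteq E$, a partition of $E^+$ into rows, and a partition of $E^+\setminus E$ into $K$-element sets, called bundles, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item The coloring $c$ extends to a map $E^+\to[K]$ that is injective on every row and every bundle.
\item For any map $E^+\to[K]$ that is injective on every row and every bundle, each color class meets $E$ in an independent set of the gammoid.
\end{enumerate}
\end{lem}

\begin{proof}
For each class of $c$, choose vertex-disjoint paths from its elements to $Z$, each meeting $Z$ only in its last vertex. Form $E^+$ by adding to $E$ a separate copy of every arc of every chosen path, colored as its path. For each vertex $v\notin Z$ and each color in $[K]$ that has no path through $v$, add also a directed loop at $v$ of that color.

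The row of a vertex $v$ consists of the added arcs with head $v$, together with $v$ itself if $v\in E$; empty rows are discarded. The bundle of a vertex $v\notin Z$ consists of the added arcs with tail $v$. Each color occurs at most once in each row and exactly once in each bundle, which gives (a).

For (b), consider the arcs of one color. Exactly one of them leaves each vertex outside $Z$, and at most one enters each vertex. None enters an element of $E$ of that color. Following these arcs from those elements therefore gives vertex-disjoint paths ending in $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k=\max\{\chi(M_1),\chi(M_2)\}$. Apply Lemma~\ref{lem:gammoid} to a $k$-coloring of $M_2$ with $K=k+2$. Let $T$ be the set of elements receiving color $k+1$ or $k+2$ in (a). Then $T$ misses the ground set of $M_1$ and has two elements in each bundle. Every row has at most two elements in $T$ and at most $k$ outside it.

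Partition $M_1$ into $k$ independent sets, and extend each to a basis using new parallel copies of elements. Take the direct sum of this matroid with a rank-one uniform matroid on each bundle. Add further rank-one uniform summands on $k$ new elements each, until the rank $n$ is at least the number of rows. The complement of $T$ is now the union of $k$ disjoint bases. Add empty rows until there are $n$ rows, and distribute the new elements so that each row has exactly $k$ elements outside $T$.

Proposition~\ref{prop:induction} gives a coloring with $k+2$ colors whose classes are rainbow and independent. In particular, it is injective on rows and bundles. On the original ground set, its classes are independent in $M_1$, and by (b) also in $M_2$.
\end{proof}

For Theorem~\ref{thm:list} we use Galvin's argument~\cite{galvin} in the following form. Suppose that each vertex of a bipartite multigraph has a linear order on its incident edges. If the list of every edge is longer than the total number of edges preceding it at its two ends, then the edges can be properly colored from their lists. Indeed, treat the colors one at a time, giving each to a stable matching of the uncolored edges that list it. Whenever an edge is passed over, one of its predecessors is colored.

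\begin{proof}[Proof of Theorem~\ref{thm:list}]
Let $c\colon E\to[k]$ be a common coloring with $k=\chi(M_1,M_2)$. Let lists of size $k$ be given, all contained in $[K]$. Apply Lemma~\ref{lem:gammoid} to $M_1$ with the coloring $c$, and to $M_2$ with the coloring $k+1-c$, using disjoint sets of added elements.

Form a multigraph whose vertices are the rows and bundles of the two constructions. Each element of $E$ joins its two rows, and each added element joins its row to its bundle. This multigraph is bipartite: one side consists of the rows for $M_1$ and the bundles for $M_2$.

Using the colors from (a) in the respective construction, order the edges increasingly at each row and decreasingly at each bundle. An element $e\in E$ has at most $(c(e)-1)+(k-c(e))=k-1$ predecessors, and an added element has at most $K-1$. Give each added element the list $[K]$. There is then a proper edge coloring from the lists. By (b), its classes meet $E$ in sets independent in both gammoids.
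\end{proof}

\section{Concluding questions}

Theorem~\ref{thm:main} falls short of the Aharoni--Berger conjecture in two respects: it uses one more color, and it restricts one of the matroids. Both limitations come from Proposition~\ref{prop:induction}. The elements of $T_0$ stay in place to mark the layers that receive no element of $D$, so a second class $T_1$ is needed for the exchanges.

\begin{qu}
Can the constant $2$ in Theorem~\ref{thm:main} be replaced by $1$? Does some constant suffice for two arbitrary matroids?
\end{qu}

Our proof treats the remaining colors as interchangeable, so it does not apply to lists. Garami's question on the gap between $\chi_\ell$ and $\chi$~\cite{garami} suggests the following case.

\begin{qu}
Is there a constant $C$ such that $\chi_\ell(M_1,M_2)\le\max\{\chi(M_1),\chi(M_2)\}+C$ whenever $M_2$ is a partition matroid?
\end{qu}

Finally, Theorem~\ref{thm:main} and Edmonds' algorithm determine $\chi(M_1,M_2)$ to within two in polynomial time when $M_2$ is a gammoid. The coloring itself is obtained from a fixed-point theorem.

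\begin{qu}
Can the coloring in Theorem~\ref{thm:main} be found in polynomial time?
\end{qu}

\end{document}
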